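\documentclass{article}
\usepackage{a4wide,times,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\OWLQL}{\textsl{OWL\,2\,QL}}
\newcommand{\q}{{\boldsymbol q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cir}{\boldsymbol{C}}
\newcommand{\ind}{\mathsf{ind}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Nearly Tight Bounds for Query Rewriting\\ over \OWLQL{} Ontologies of Depth 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a polylogarithmic factor in the exponent, the worst-case size of rewritings of conjunctive queries and \OWLQL{} ontologies of total size $N$. It is $2^{\Theta(N)}$ for positive existential rewritings, and lies between $2^{N/\log^{O(1)}N}$ and $2^{O(N)}$ for nonrecursive datalog rewritings. Ontologies of depth~2 suffice for both lower bounds. The datalog bound rests on a new result in circuit complexity: an explicit monotone function of $n$ variables requires monotone circuits of size $2^{n/\log^9 n}$, whereas earlier bounds for explicit functions did not go beyond the exponent $\sqrt n$. We also show that, over any fixed ontology, all conjunctive queries have positive existential rewritings of polynomial size.
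\end{abstract}


\section{Introduction}\label{intro}

How long must a rewriting of a conjunctive query (CQ) over an \OWLQL{} ontology be? In ontology-based data access, a CQ $\q$ and an ontology $\T$ are compiled into a single database query that returns the certain answers to $\q$ over $\T$ and any given data. The usual targets of this compilation are positive existential (PE) formulas and nonrecursive datalog (NDL) programs.

Kikot, Kontchakov, Podolskii and Zakharyaschev showed that neither target admits rewritings of polynomial size~\cite{KKPZ12}, even for ontologies of depth~2~\cite{KKPZ14}. Later work classified queries and ontologies according to whether polynomial rewritings exist~\cite{Price14,JACM18}. The lower bounds in these papers are exponential in a fractional power of $N=|\q|+|\T|$. For example, \cite{KKPZ14} encodes $k$-cliques in $n$-vertex graphs with $N=\Theta(n^2k)$, which gives $2^{\Omega(N^{1/3})}$ for PE- and $2^{N^{1/8-o(1)}}$ for NDL-rewritings.

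For NDL-rewritings, a better encoding cannot by itself bring the exponent close to $N$, because the bounds are imported from monotone circuit complexity. There, the line of research opened by Razborov~\cite{Razborov85} and Andreev~\cite{Andreev85} led to the bound $2^{\Omega(\sqrt n/\log n)}$ of Cavalar, Kumar and Rossman~\cite{CKR22} for the $n$-variable function of Harnik and Raz~\cite{HR00}. To the best of our knowledge, no bound for an explicit function has passed the exponent $\sqrt n$; see~\cite{Rao26,Sheshadri26,CFMSY26} for recent work.

We prove the following:
\begin{enumerate}\itemsep=0pt
\item[(\emph{i})] a monotone function of $n$ variables in NP requires monotone circuits of size $2^{n/\log^9 n}$;
\item[(\emph{ii})] some CQs and ontologies of depth 2 only have NDL-rewritings of size $2^{\Omega(N/\log^{14}N)}$;
\item[(\emph{iii})] some CQs and ontologies of depth 2 only have PE-rewritings of size $2^{\Omega(N)}$;
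\item[(\emph{iv})] every CQ and ontology with $s$ predicates, of any depth, have a PE-rewriting of size $O(s2^s)+N^{O(1)}$.
\end{enumerate}
By (\emph{iv}), the exponent in (\emph{iii}) is optimal up to a constant factor, and the one in (\emph{ii}) up to a polylogarithmic factor. As $s$ counts only the predicates of the ontology, (\emph{iv}) also gives polynomial rewritings over every fixed ontology, which answers question~(\emph{iii}) in the conclusions of~\cite{KKPZ14}.

Most of the work goes into (\emph{i}). We follow Razborov's method of approximations and, like Harnik and Raz, draw the positive inputs from a distribution with bounded independence. The new element is that the approximators are monotone \emph{formulas} of bounded size and arbitrary depth, in place of DNFs of bounded width. In Section~\ref{sec:formulas}, we prove a spectral inequality for such formulas. In Section~\ref{sec:circuits}, we combine it with the theorem of Park and Pham~\cite{PP24} to shrink a formula at the cost of an exponentially small error, which can then be done at every gate of a circuit. For (\emph{iii}), we need a $2^{\Omega(n)}$ bound for monotone formulas. Such bounds are due to Pitassi and Robere~\cite{PR17}; our inequality gives a short proof of the version required here. Section~\ref{sec:depth2} transfers both bounds to rewritings.

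Gottlob and Schwentick~\cite{GS12} (see also~\cite{Price14,Avigad03}) obtained polynomial rewritings by guessing a derivation with the help of two distinct constants, assumed to occur in all data instances. We prove (\emph{iv}) in Section~\ref{sec:fixed} by using their idea without this assumption. For one particular ontology and family of CQs, polynomial first-order rewritings were given in~\cite{PODS17}.


\section{Rewritings and Monotone Functions}\label{sec:prelim}

We adopt the setting of~\cite{KKPZ14}. An \emph{ontology} $\T$ is a finite set of \emph{tuple-generating dependencies} (tgds)
\begin{equation*}
\forall\vec x\,\bigl(\varphi(\vec x)\to\exists\vec y\,\textstyle\bigwedge_i\psi_i(\vec x,\vec y)\bigr)
\end{equation*}
with at most two variables each, where $\varphi$ and the $\psi_i$ are constant-free unary or binary atoms. A \emph{CQ} $\q(\vec x)$ is a nonempty conjunction of such atoms in which all variables except $\vec x$ are existentially quantified. A \emph{data instance} $\A$ is a finite set of ground atoms, and $\ind(\A)$ is the set of its constants. We have $\T,\A\models\q(\vec a)$ iff $\q(\vec a)$ maps homomorphically to the \emph{chase} of $(\T,\A)$, which is obtained by applying the tgds and witnessing their existential quantifiers by fresh \emph{labelled nulls}. The \emph{depth} of $\T$ is the maximal length, over all chases, of a chain of nulls each of which is introduced for the previous one.

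A \emph{PE-rewriting} of $\q(\vec x)$ and $\T$ is a constant-free formula $\q'(\vec x)$, built from atoms and equalities using $\land$, $\lor$ and $\exists$, such that
\begin{equation}\label{eq:rew}
\T,\A\models\q(\vec a)\quad\text{iff}\quad\A\models\q'(\vec a),\qquad\text{for all $\A$ and $\vec a\subseteq\ind(\A)$}.
\end{equation}
An \emph{NDL-rewriting} is a constant-free nonrecursive datalog program with a goal predicate that has the same property. For rewritings \emph{over complete data}, \eqref{eq:rew} is only required of those $\A$ that contain all ground atoms entailed by $(\T,\A)$. Our lower bounds hold even for this weaker notion, and our upper bounds hold over arbitrary data. The size of a query, ontology or rewriting is its number of symbols, with each variable and predicate counted as one symbol.

We identify $\{0,1\}^n$ with the subsets of $[n]=\{1,\dots,n\}$, and a Boolean function with the family of sets it accepts. \emph{Monotone} formulas and circuits use binary $\land$ and $\lor$ and the constants $0$ and $1$. The size $|h|$ of a Boolean formula $h$ is the number of variable occurrences in it; the size of a circuit is its number of gates. Logarithms are to base~2.

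Our hard functions will be given by 3-CNFs, in which every clause has one, two or three literals. For a 3-CNF $\Phi$ with distinguished variables $u_1,\dots,u_n$, and possibly other variables, define a monotone function by
\begin{equation*}
f_\Phi(V)=1\quad\text{iff}\quad\text{some assignment satisfying $\Phi$ makes all $u_i$ with $i\notin V$ false}.
\end{equation*}

Let $\mu_p$ be the distribution on the subsets of $[n]$ that includes each element independently with probability~$p$. A distribution $\nu$ is \emph{$(p,k)$-independent} if it agrees with $\mu_p$ on every set of at most $k$ coordinates. We write $\nu(f)$ for the probability that $f(X)=1$ when $X$ is drawn from $\nu$. For monotone $f$, the value $\mu_p(f)$ is nondecreasing in $p$.


\section{Monotone Formulas and Bounded Independence}\label{sec:formulas}

Fix $0<p<r<1$, an integer $t\ge1$ and a $(p,2t)$-independent distribution $\nu$. For $b\in\{0,1\}$ and $S,X\subseteq[n]$, set
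\begin{equation*}
\chi^p(b)=\frac{b-p}{\sqrt{p(1-p)}},\qquad
\chi^p_S(X)=\prod_{i\in S}\chi^p(\one[i\in X]),\qquad
\rho=\sqrt{\frac{p(1-r)}{r(1-p)}}\ <\ 1,
\end{equation*}
and define $\chi^r$ and $\chi^r_S$ in the same way. A direct calculation gives
\begin{equation}\label{eq:ids}
\rho\,\chi^p(1)\,\chi^r(0)=-1,\qquad\qquad \rho\,\chi^p(0)\,\chi^r(1)=-\rho^2.
\end{equation}
The $\chi^r_S$ form an orthonormal basis of $L^2(\mu_r)$. The $\chi^p_S$ with $|S|\le t$ are orthonormal in $L^2(\nu)$, because a product of two of them depends on at most $2t$ coordinates. For a real function $\phi$ on the subsets of $[n]$, let
\begin{equation*}
\hat\phi(S)=\mathbb E_{X\sim\nu}\bigl[\phi(X)\chi^p_S(X)\bigr],\qquad\qquad
(\Lambda\phi)(V)=\sum_{|S|\le t}\rho^{|S|}\,\hat\phi(S)\,\chi^r_S(V).
\end{equation*}
We regard $\Lambda$ as a linear map from $L^2(\nu)$ to $L^2(\mu_r)$. Thus, $\|\phi\|$ is always the norm in $L^2(\nu)$, and norms of expressions involving $\Lambda\phi$ are taken in $L^2(\mu_r)$. We have $\Lambda 1=1$ and, by Bessel's inequality,
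\begin{equation}\label{eq:bessel}
\hat\phi(\emptyset)^2\ \le\ \|\Lambda\phi\|^2\ =\ \sum_{|S|\le t}\rho^{2|S|}\hat\phi(S)^2\ \le\ \sum_{|S|\le t}\hat\phi(S)^2\ \le\ \|\phi\|^2.
\end{equation}

Informally, $\Lambda$ is the low-degree part of the standard noise operator that adds random elements to $X$, raising the density from $p$ to $r$. That operator never removes an element. Item (\emph{i}) below says that truncation almost preserves this property.

\begin{lemma}\label{lem:subcube}
Let $i\in[n]$ and $T\subseteq[n]$.

\textup{(}i\textup{)} If $\phi(X)=0$ whenever $i\notin X$, then $\|\Lambda\phi\cdot\one[i\notin V]\|\le\rho^t\|\phi\|$.

\textup{(}ii\textup{)} If $\phi(X)=0$ whenever $X\cap T\ne\emptyset$, then $\|\Lambda\phi\cdot\one[T\subseteq V]\|\le(2\sqrt r)^{|T|}\|\Lambda\phi\|$.

\textup{(}iii\textup{)} For any $\phi$, we have $\|\Lambda\phi\cdot\one[T\subseteq V]\|^2\le(r+\rho^2)^{|T|}\|\phi\|^2$.
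\end{lemma}
\begin{proof}
Let $E$ be the event that all coordinates of $V$ in $T$ are equal to $b\in\{0,1\}$. Substituting these values in $\Lambda\phi$ and using orthonormality in the remaining coordinates, we obtain
\begin{equation}\label{eq:subcube}
\|\Lambda\phi\cdot\one_E\|^2=\mu_r(E)\sum_{\substack{S\cap T=\emptyset\\|S|\le t}}\rho^{2|S|}c_S^2,
\qquad\text{where}\quad
c_S=\sum_{\substack{J\subseteq T\\|J|\le t-|S|}}\bigl(\rho\chi^r(b)\bigr)^{|J|}\hat\phi(S\cup J).
\end{equation}

(\emph{i}) Take $T=\{i\}$ and $b=0$. For $i\notin S$, we have $\hat\phi(S\cup\{i\})=\chi^p(1)\hat\phi(S)$. So, by~\eqref{eq:ids}, $c_S=0$ if $|S|<t$, while $c_S=\hat\phi(S)$ if $|S|=t$. The claim follows from~\eqref{eq:bessel} and~\eqref{eq:subcube}.

(\emph{ii}) Take $b=1$. Now $\hat\phi(S\cup J)=\chi^p(0)^{|J|}\hat\phi(S)$ in~\eqref{eq:subcube}. By~\eqref{eq:ids}, $|c_S|\le(1+\rho^2)^{|T|}|\hat\phi(S)|\le2^{|T|}|\hat\phi(S)|$. Hence $\|\Lambda\phi\cdot\one_E\|^2\le(4r)^{|T|}\|\Lambda\phi\|^2$.

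(\emph{iii}) Take $b=1$. By the Cauchy--Schwarz inequality,
\begin{equation*}
c_S^2\ \le\ \Bigl(1+\rho^2\,\frac{1-r}{r}\Bigr)^{|T|}\sum_{J\subseteq T,\ |J|\le t-|S|}\hat\phi(S\cup J)^2.
\end{equation*}
We sum over $S$, multiply by $\mu_r(E)=r^{|T|}$ and apply~\eqref{eq:bessel}.
\end{proof}

We now extend (\emph{i}) from variables to formulas. The induction step is the subadditivity of the squared spectral norm, familiar from lower bounds for general formulas~\cite{Koutsoupias93,LLS06}.

\begin{lemma}\label{lem:spectral}
Let $h$ be a monotone formula, and let $\phi(X)=0$ whenever $h(X)=0$. Then
\begin{equation*}
\|\Lambda\phi\cdot\one[h(V)=0]\|^2\ \le\ |h|\,\rho^{2t}\,\|\phi\|^2.
\end{equation*}
\end{lemma}
\begin{proof}
If $h$ is a constant, the left-hand side is $0$. If $h$ is a variable, we use Lemma~\ref{lem:subcube}~(\emph{i}). If $h=h_1\land h_2$, then the induction hypothesis applies to $\phi$ with each $h_j$, and $\one[h=0]\le\one[h_1=0]+\one[h_2=0]$; so it suffices to add the two inequalities. If $h=h_1\lor h_2$, let $\phi_1=\phi\cdot\one[h_1=1]$ and $\phi_2=\phi-\phi_1$. These functions have disjoint supports, and $\phi_j$ vanishes wherever $h_j$ does. As $h(V)=0$ implies $h_1(V)=h_2(V)=0$, we obtain
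\begin{equation*}
\|\Lambda\phi\cdot\one[h=0]\|\ \le\ \rho^t\bigl(\sqrt{|h_1|}\,\|\phi_1\|+\sqrt{|h_2|}\,\|\phi_2\|\bigr)\ \le\ \rho^t\sqrt{|h|}\,\|\phi\|.\qedhere
\end{equation*}
\end{proof}

\begin{corollary}\label{cor:formula}
If $h$ is a monotone formula with $\nu(h)\ge3/4$ and $\mu_r(h)\le1/4$, then $|h|\ge\rho^{-2t}/8$.
\end{corollary}
\begin{proof}
Take $\phi=h$. By~\eqref{eq:bessel}, $\|\Lambda\phi-1\|\le\|\phi-1\|\le1/2$. The norm of $\one[h=0]$ in $L^2(\mu_r)$ is at least $\sqrt3/2$. So $\|\Lambda\phi\cdot\one[h=0]\|^2\ge(\sqrt3-1)^2/4>1/8$, and Lemma~\ref{lem:spectral} applies.
\end{proof}

This gives the following variant of the theorem of Pitassi and Robere~\cite{PR17}. What matters for rewritings is that the CNF is of linear size.

\begin{theorem}\label{thm:formula}
For all sufficiently large $n$ divisible by $30$, there is a 3-CNF $\Phi_n$ with $O(n)$ clauses such that every monotone formula computing $f_{\Phi_n}$ is of size $2^{\Omega(n)}$.
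\end{theorem}
\begin{proof}
We use Gallager's low-density parity-check codes with column weight 3 and row weight 30~\cite[Chapter~2]{Gallager63}. There are $\gamma>0$ and, for all sufficiently large such $n$, an $(n/10)\times n$ matrix $H$ over $\mathbb F_2$ with three ones in each column, in which any $\lfloor\gamma n\rfloor$ columns are linearly independent. Let $X_{\vec s}$ be the support of $\vec sH$. For uniformly random $\vec s\in\mathbb F_2^{n/10}$, the distribution $\nu$ of $X_{\vec s}$ is $(1/2,2t)$-independent with $t=\lfloor\gamma n/2\rfloor$.

A Boolean circuit of size $O(n)$ can check that $\vec u=\vec sH$ and that $\vec u$ has at least $n/3$ ones. Introducing a variable for each gate turns it into a 3-CNF $\Phi_n$ with $O(n)$ clauses. Then $f=f_{\Phi_n}$ accepts $V$ iff $V$ contains some $X_{\vec s}$ with $|X_{\vec s}|\ge n/3$. By Chebyshev's inequality, $\nu(f)\ge1-9/n$. By the union bound, $\mu_{2/3}(f)\le2^{n/10}(2/3)^{n/3}=o(1)$. For $p=1/2$ and $r=2/3$, we have $\rho^2=1/2$, and so Corollary~\ref{cor:formula} gives the lower bound $2^t/8$.
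\end{proof}


\section{Approximating Monotone Circuits by Formulas}\label{sec:circuits}

A family $\G$ of sets \emph{covers} a family $\F$ if every member of $\F$ contains a member of $\G$. Call $\G$ \emph{$\theta$-cheap} if $\sum_{T\in\G}\theta^{|T|}\le1/2$; such a family does not contain $\emptyset$. We need the following case of the Kahn--Kalai conjecture, proved by Park and Pham.

\begin{theorem}[{\cite[Theorem~1.1]{PP24}}]\label{thm:PP}
There is a constant $K\ge4$ with the following property. If $n\ge2$ and $0<\theta\le1/(4K\log n)$, then every upward closed family $\F$ on a ground set of at most $n$ elements with $\mu_{1/4}(\F)\le1/2$ has a $\theta$-cheap cover.
\end{theorem}

If membership in $\F$ depends only on some of the coordinates, we take those as the ground set, so that the cover involves no others.

Throughout this section, $n\ge 2$, $0<\theta\le1/(4K\log n)\le1/16$, and $w\ge1$ is an integer. We use Section~\ref{sec:formulas} with
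\begin{equation*}
p=\theta^4,\qquad r=\theta^2,\qquad t=14w
\end{equation*}
and an arbitrary $(p,28w)$-independent distribution $\nu$. Note that $\rho^2\le p/r=\theta^2$. We say `cheap' for `$\theta$-cheap', and call a monotone formula \emph{short} if its size is at most $\theta^{-3w}$.

By Theorem~\ref{thm:PP}, a monotone function that rejects most inputs has a cheap cover. This cover may consist of large sets, whose probability under $\nu$ we cannot control. The key lemma shows that, for a short formula, small sets cover all of the accepted inputs apart from an exponentially small part of $\nu$. In the proof, we pass to a maximising subset, as one does to obtain a spread family~\cite{ALWZ21}, but we maximise a norm of $\Lambda\phi$ instead of a probability.

\begin{lemma}\label{lem:key}
Let $h$ be a short formula with $\mu_{1/2}(h)\le1/4$. Then there is a cheap family $\G$, each member of which consists of at most $2w$ variables of $h$, such that
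\begin{equation*}
\nu\{X\mid h(X)=1\text{ and $X$ contains no member of }\G\}\ \le\ \theta^{2w}.
\end{equation*}
\end{lemma}
\begin{proof}
For $C\subseteq[n]$, let $h_C(V)=h(V\cup C)$. The family
\begin{equation*}
\U=\{C\subseteq[n]\mid\mu_{1/4}(h_C)>1/2\}
\end{equation*}
is upward closed and depends only on the variables of $h$. The union of two independent samples from $\mu_{1/4}$ has distribution $\mu_{7/16}$, and so $\mu_{1/4}(\U)/2\le\mu_{7/16}(h)\le1/4$. By Theorem~\ref{thm:PP}, $\U$ has a cheap cover. Let $\G$ consist of its members of size at most $2w$, and let
\begin{equation*}
\B=\{X\mid h(X)=1\text{ and no $C\subseteq X$ with $|C|\le2w$ belongs to }\U\}.
\end{equation*}
Every $X\notin\B$ with $h(X)=1$ contains a member of $\G$. So it is enough to show that $\nu(\B)\le\theta^{2w}$. Suppose otherwise.

For $C\subseteq[n]$, define
\begin{equation*}
\kappa(C)=\max\bigl\{\|\Lambda\phi\|\ \bigm|\ |\phi|\le1\text{ everywhere, and $\phi(X)=0$ unless $X\in\B$ and $C\subseteq X$}\bigr\}.
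\end{equation*}
By~\eqref{eq:bessel}, $\kappa(\emptyset)\ge\nu(\B)>\theta^{2w}$, and $\kappa(C)\le p^{|C|/2}=\theta^{2|C|}$ whenever $|C|\le t$. Among the sets of size at most $t$, choose $C$ with the largest $\kappa(C)\theta^{-|C|}$. Then $\theta^{2w}<\kappa(C)\theta^{-|C|}\le\theta^{|C|}$, whence
\begin{equation}\label{eq:core}
|C|<2w\qquad\text{and}\qquad\kappa(C)>\theta^{4w}.
\end{equation}
As $t=14w$, the choice of $C$ also gives
\begin{equation}\label{eq:spread}
\kappa(C\cup J)\le\theta^{|J|}\kappa(C),\qquad\text{for all $J$ with $J\cap C=\emptyset$ and $|J|\le12w$}.
\end{equation}

Since $\kappa(C)>0$, some member of $\B$ contains $C$. By~\eqref{eq:core} and the definition of $\B$, we have $C\notin\U$, that is, $\mu_{1/4}(h_C)\le1/2$. Using Theorem~\ref{thm:PP} again, we find a cheap cover $\G'$ of $h_C$ whose members are disjoint from $C$. It also covers $h$, because $h\le h_C$. Let $\phi$ attain the maximum in $\kappa(C)$. Then $\|\phi\|\le1$ and
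\begin{equation}\label{eq:split}
\kappa(C)^2\ \le\ \|\Lambda\phi\cdot\one[h(V)=0]\|^2\ +\ \sum_{T\in\G'}\|\Lambda\phi\cdot\one[T\subseteq V]\|^2.
\end{equation}
By Lemma~\ref{lem:spectral}, the first term is at most $\theta^{-3w}\theta^{28w}=\theta^{25w}$. For the other terms, there are two cases.
\begin{itemize}
\item[--] Suppose $|T|\le12w$. We write $\phi=\sum_{J\subseteq T}\phi_J$ with $\phi_J=\phi\cdot\one[X\cap T=J]$. The function $\phi_J$ is admissible in the definition of $\kappa(C\cup J)$ and vanishes on the sets that meet $T\setminus J$. By Lemma~\ref{lem:subcube}~(\emph{ii}) and~\eqref{eq:spread},
\begin{equation*}
\|\Lambda\phi\cdot\one[T\subseteq V]\|\le\sum_{J\subseteq T}\|\Lambda\phi_J\cdot\one[T\setminus J\subseteq V]\|
\le\sum_{J\subseteq T}(2\theta)^{|T\setminus J|}\theta^{|J|}\kappa(C)=(3\theta)^{|T|}\kappa(C).
\end{equation*}
As $9\theta^2\le\theta$, the term for $T$ in~\eqref{eq:split} is at most $\theta^{|T|}\kappa(C)^2$.

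\item[--] Suppose $|T|>12w$. By Lemma~\ref{lem:subcube}~(\emph{iii}) and $2\theta\le\theta^{3/4}$, the term for $T$ is at most $(2\theta^2)^{|T|}\le\theta^{|T|}\theta^{9w}$.
\end{itemize}
Since $\G'$ is cheap, \eqref{eq:split} yields $\kappa(C)^2\le\theta^{25w}+\kappa(C)^2/2+\theta^{9w}/2$. Thus, $\kappa(C)^2\le3\theta^{9w}<\theta^{8w}$, contrary to~\eqref{eq:core}.
\end{proof}

Next, we use covers of the accepted and of the rejected inputs to shrink a short formula.

\begin{lemma}\label{lem:shrink}
For every short formula $h$, there is a monotone formula $h^\dag$ of size at most $\theta^{-3w}/2$ such that
\begin{equation*}
\nu(h\land\neg h^\dag)\le4\theta^w\qquad\text{and}\qquad\mu_{1-p}(\neg h\land h^\dag)\le2\theta^w.
\end{equation*}
\end{lemma}
\begin{proof}
For a pair $\sigma=(I,O)$ of disjoint subsets of $[n]$, let $|\sigma|=|I|+|O|$, and let $h_\sigma$ be the short formula obtained from $h$ by setting the variables in $I$ to $1$ and those in $O$ to $0$. A set $X$ \emph{agrees with} $\sigma$ if $I\subseteq X$ and $O\cap X=\emptyset$; in this case, $h_\sigma(X)=h(X)$.

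We build a tree whose nodes are labelled with such pairs, starting from the root $(\emptyset,\emptyset)$, and assign a formula $g_\sigma$ to each node. We refer to nodes by their labels, although a label may be repeated. A node $\sigma=(I,O)$ is of one of three kinds.
\begin{itemize}
\item[--] If $|\sigma|\ge w$, then $\sigma$ is \emph{terminal}. We set $g_\sigma=0$ if $|I|\ge|O|$, and $g_\sigma=1$ otherwise.

\item[--] If $|\sigma|<w$ and $\mu_{1/2}(h_\sigma)\le1/4$, then $\sigma$ is an \emph{$\lor$-node}. Let $\G_\sigma$ be the family given by Lemma~\ref{lem:key} for $h_\sigma$. The children of $\sigma$ are the $(I\cup T,O)$, for $T\in\G_\sigma$, and
\begin{equation*}
g_\sigma=\bigvee_{T\in\G_\sigma}\Bigl(g_{(I\cup T,O)}\land\bigwedge_{i\in T}u_i\Bigr).
\end{equation*}

\item[--] If $|\sigma|<w$ and $\mu_{1/2}(h_\sigma)>1/4$, then $\sigma$ is an \emph{$\land$-node}. The family $\F=\{Z\mid h_\sigma([n]\setminus Z)=0\}$ is upward closed. If a union of two sets is outside $\F$, then so are both sets. Hence $(1-\mu_{1/4}(\F))^2\ge1-\mu_{7/16}(\F)=\mu_{9/16}(h_\sigma)>1/4$. By Theorem~\ref{thm:PP}, $\F$ has a cheap cover $\G_\sigma$ whose members are disjoint from $I\cup O$. The children of $\sigma$ are the $(I,O\cup T)$, for $T\in\G_\sigma$, and
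\begin{equation*}
g_\sigma=\bigwedge_{T\in\G_\sigma}\Bigl(g_{(I,O\cup T)}\lor\bigvee_{i\in T}u_i\Bigr).
\end{equation*}
\end{itemize}
Here $u_i$ is the $i$th input variable, an empty disjunction is $0$, and an empty conjunction is $1$. The tree is finite because $|\sigma|$ increases along each edge. Let $h^\dag$ be the formula at the root. As all $\G_\sigma$ are cheap, the sum of $\theta^{|\sigma|}$ over the nodes of depth $d$ is at most $2^{-d}$, and so
\begin{equation}\label{eq:kraft}
\sum_{\text{nodes }\sigma}\theta^{|\sigma|}\ \le\ 2.
\end{equation}

We first bound the size. Consider $T\in\G_\sigma$ with $|T|\ge w$. The corresponding child is terminal, with formula $0$ if $\sigma$ is an $\lor$-node and $1$ if $\sigma$ is an $\land$-node. So its disjunct or conjunct can be omitted from $g_\sigma$ without changing the function. All remaining nodes have $|\sigma|<2w$. By~\eqref{eq:kraft}, there are at most $2\theta^{-2w}$ of them, and each accounts for fewer than $w$ variable occurrences. After these omissions, $|h^\dag|\le2w\theta^{-2w}\le\theta^{-3w}/2$. In the rest of the proof, we work with the full tree.

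Call $X$ \emph{exceptional} if, for some $\lor$-node $\sigma$, we have $h_\sigma(X)=1$ but $X$ contains no member of $\G_\sigma$. By~\eqref{eq:kraft}, there are at most $2\theta^{-w}$ $\lor$-nodes. So, by Lemma~\ref{lem:key}, the exceptional sets have $\nu$-measure at most $2\theta^w$. Suppose $X$ is not exceptional, $h(X)=1$ and $h^\dag(X)=0$. We descend from the root through nodes $\sigma$ such that $X$ agrees with $\sigma$ and $g_\sigma(X)=0$. At an $\lor$-node, $X$ contains some $T\in\G_\sigma$, and we move to the child for $T$. At an $\land$-node, we move to the child in a false conjunct. We end at a terminal node $\sigma=(I,O)$ with $I\subseteq X$ and $|I|\ge|\sigma|/2$. As $I$ only grows at $\lor$-nodes, by at most $2w$ elements at a time, we have $|I|<3w$. Therefore,
\begin{equation*}
\nu\{X\mid I\subseteq X\}=p^{|I|}\le\theta^{2|\sigma|}\le\theta^w\theta^{|\sigma|}.
\end{equation*}
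By~\eqref{eq:kraft}, these probabilities sum to at most $2\theta^w$, which gives the first inequality of the lemma.

Finally, suppose $h(X)=0$ and $h^\dag(X)=1$. This time we descend through nodes $\sigma$ such that $X$ agrees with $\sigma$ and $g_\sigma(X)=1$. At an $\lor$-node, we move to the child in a true disjunct. At an $\land$-node, $h_\sigma(X)=0$, so some $T\in\G_\sigma$ is disjoint from $X$, and we move to the child for $T$. We end at a terminal node with $O\cap X=\emptyset$ and $|O|>|\sigma|/2$. Under $\mu_{1-p}$, the probability of $O\cap X=\emptyset$ is $p^{|O|}\le\theta^w\theta^{|\sigma|}$. Now~\eqref{eq:kraft} gives the second inequality.
\end{proof}

\begin{theorem}\label{thm:criterion}
Every monotone circuit $\Cir$ with $\nu(\Cir)\ge7/8$ and $\mu_{1-p}(\Cir)\le1/8$ has more than $\theta^{-w}/32$ gates.
\end{theorem}
\begin{proof}
We assign to each node of $\Cir$ an \emph{approximator}, which is a monotone formula of size at most $\theta^{-3w}/2$. Variables and constants are their own approximators. Consider a gate $\circ\in\{\land,\lor\}$ whose inputs have approximators $h_1$ and $h_2$. The formula $h=h_1\circ h_2$ is short, and we assign $h^\dag$ to the gate. We say that the gate \emph{loses} $X$ if $h(X)>h^\dag(X)$, and \emph{gains} $X$ if $h(X)<h^\dag(X)$.

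Let $g$ be the approximator of the output. By induction and monotonicity, $g(X)\ge\Cir(X)$ if no gate loses $X$, and $g(X)\le\Cir(X)$ if no gate gains $X$. If $\Cir$ has at most $\theta^{-w}/32$ gates, then Lemma~\ref{lem:shrink} gives $\nu(g)\ge3/4$ and $\mu_r(g)\le\mu_{1-p}(g)\le1/4$. By Corollary~\ref{cor:formula}, $|g|\ge\theta^{-28w}/8>\theta^{-3w}$, which is a contradiction.
\end{proof}

We apply this criterion to a variant of the functions of Andreev~\cite{Andreev85} and Harnik and Raz~\cite{HR00}.

\begin{theorem}\label{thm:circuit}
For all sufficiently large $n=2^k$, there is a 3-CNF $\Psi_n$ with $n$ distinguished variables and $O(n\log^5n)$ clauses such that every monotone circuit computing $f_{\Psi_n}$ is of size at least $2^{n/\log^9n}$. The $\Psi_n$ can be constructed in time polynomial in $n$, and so the family $f_{\Psi_n}$ is in \textup{NP}.
\end{theorem}
\begin{proof}
We may assume that $K$ is an integer. Let $\theta$ be the largest power of $2$ not exceeding $1/(4Kk)$, and let
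\begin{equation*}
p=\theta^4,\qquad\qquad w=\lfloor p^2n/(56k)\rfloor=\Theta(n/k^9).
\end{equation*}
We identify $[n]$ with the field $\mathbb F_{2^k}$, whose elements are written as $k$-bit vectors. For a polynomial $P$ of degree less than $28w$ over this field, set
\begin{equation*}
X_P=\{a\in\mathbb F_{2^k}\mid\text{the first $\log(1/p)$ bits of $P(a)$ are zero}\}.
\end{equation*}
The values of a uniformly random such $P$ at any $28w$ points are uniform and independent. So the distribution $\nu$ of $X_P$ is $(p,28w)$-independent.

Let $f(V)=1$ iff $V$ contains some $X_P$ with $|X_P|\ge pn/2$. By Chebyshev's inequality, $\nu(f)\ge1-4/(pn)=1-o(1)$. By the union bound,
\begin{equation*}
\mu_{1-p}(f)\ \le\ 2^{28wk}(1-p)^{pn/2}\ \le\ (2/e)^{p^2n/2}\ =\ o(1).
\end{equation*}
By Theorem~\ref{thm:criterion}, monotone circuits for $f$ have more than $\theta^{-w}/32=2^{\Omega(n\log k/k^9)}$ gates. For large $n$, this is at least $2^{n/k^9}$.

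It remains to construct $\Psi_n$. Fast multipoint evaluation computes all $n$ values of $P$ from its coefficients by an arithmetic circuit with $O(n\log^2n\log\log n)$ additions and multiplications~\cite[Chapters~8--10]{GG13}. Each field operation takes $O(k^2)$ Boolean gates. So a Boolean circuit of size $O(nk^5)$, given $\vec u$ and the coefficients of $P$, can check that $\vec u$ is the characteristic vector of $X_P$ and has at least $pn/2$ ones. Introducing a variable for each gate gives a 3-CNF $\Psi_n$ with $f_{\Psi_n}=f$.
\end{proof}


\section{Rewritings over Ontologies of Depth 2}\label{sec:depth2}

As in~\cite{KKPZ12,KKPZ14}, we compute Boolean functions by answering CQs over data with a single individual. To preserve the exponents obtained above, we need an encoding of linear size.

Let $\Phi$ be a 3-CNF with $m$ clauses, which we regard as sets of literals. Below, $c$ ranges over the clauses, $\ell$ over the variables of $\Phi$ and their negations, and $v(\ell)$ is the variable of $\ell$. The Boolean CQ $\q_\Phi$ consists of the atoms
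\begin{equation*}
R_{c,\ell}(y_c,x_{c,\ell}),\qquad S_{v(\ell)}(z_{v(\ell)},x_{c,\ell}),\qquad\text{for all $c$ and $\ell\in c$}.
\end{equation*}
The ontology $\T_\Phi$ has two tgds for each literal $\ell$:
\begin{align*}
A_\ell(x)&\to\exists y\,\Bigl[B_\ell(y)\land S_{v(\ell)}(y,x)\land\bigwedge_{c\ni\ell}\ \bigwedge_{\ell'\in c\setminus\{\ell\}}R_{c,\ell'}(y,x)\Bigr],\\
B_\ell(x)&\to\exists y\,\Bigl[S_{v(\ell)}(x,y)\land\bigwedge_{c\ni\ell}R_{c,\ell}(x,y)\Bigr].
\end{align*}
It is of depth~2, and $|\q_\Phi|+|\T_\Phi|=O(m)$. Given $V\subseteq[n]$, call a literal \emph{available} unless it is a positive literal $u_i$ with $i\notin V$. Let $\A_V=\{A_\ell(a)\mid\ell\text{ is available}\}$.

\begin{lemma}\label{lem:encode}
The data instance $\A_V$ is complete, and $\T_\Phi,\A_V\models\q_\Phi$ iff $f_\Phi(V)=1$.
\end{lemma}
\begin{proof}
For each available $\ell$, the chase has a null $b_\ell$ introduced by the first tgd and a null $d_\ell$ introduced by the second. It contains no new atoms over $a$ alone, so $\A_V$ is complete. Its binary relations are
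\begin{equation*}
R_{c,\ell}=\{(b_\ell,d_\ell)\}\cup\{(b_{\ell'},a)\mid\ell'\in c\setminus\{\ell\}\},\qquad
S_u=\{(b_\ell,a),(b_\ell,d_\ell)\mid v(\ell)=u\},
\end{equation*}
where pairs involving the nulls of unavailable literals are omitted.

$(\Rightarrow)$ Let $g$ be a homomorphism from $\q_\Phi$ to the chase. For each variable $u$, we have $g(z_u)=b_\ell$ with an available $\ell\in\{u,\neg u\}$, and we make this literal true. Then every $u_i$ with $i\notin V$ is false. For each clause $c$, we have $g(y_c)=b_\ell$ with some $\ell\in c$. The $R_{c,\ell}$-atom forces $g(x_{c,\ell})=d_\ell$, and then the $S_{v(\ell)}$-atom forces $g(z_{v(\ell)})=b_\ell$. So $c$ is satisfied.

$(\Leftarrow)$ Take an assignment witnessing $f_\Phi(V)=1$. All of its true literals are available. We send $z_{v(\ell)}$ to $b_\ell$, for every true $\ell$. In each clause $c$, we pick a true literal $\ell$ and send $y_c$ to $b_\ell$, $x_{c,\ell}$ to $d_\ell$, and the other $x_{c,\ell'}$ to $a$. By the description of the chase, this map is a homomorphism.
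\end{proof}

\begin{theorem}\label{thm:main}
For every sufficiently large $N$,

\textup{(}i\textup{)} there are a CQ and an ontology of depth $2$, of total size at most $N$, all of whose NDL-rewritings are of size $2^{\Omega(N/\log^{14}N)}$;

\textup{(}ii\textup{)} there are a CQ and an ontology of depth $2$, of total size at most $N$, all of whose PE-rewritings are of size $2^{\Omega(N)}$.

\noindent Both bounds also hold for rewritings over complete data.
\end{theorem}
\begin{proof}
Consider a rewriting of $\q_\Phi$ and $\T_\Phi$ of size $M$. As $\ind(\A_V)=\{a\}$, we can evaluate it over $\A_V$ by replacing all individual variables with $a$ and dropping the quantifiers. All equalities become true. The truth value in $\A_V$ of $A_{u_i}(a)$ is the $i$th bit of $V$, that of any other $A_\ell(a)$ is $1$, and that of all remaining atoms is $0$.

By Lemma~\ref{lem:encode}, a PE-rewriting thus turns into a monotone formula of size at most $M$ computing $f_\Phi$. An NDL-rewriting turns into an acyclic propositional program, in which the value of an atom is the disjunction of its value in $\A_V$ and the bodies of its clauses. This is a monotone circuit of size $O(M)$ computing $f_\Phi$.

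For (\emph{i}), we take the CNF $\Psi_n$ from Theorem~\ref{thm:circuit} with a suitable power of two $n=\Theta(N/\log^5N)$. For (\emph{ii}), we take $\Phi_n$ from Theorem~\ref{thm:formula} with $n=\Theta(N)$.
\end{proof}


\section{Upper Bounds and Fixed Ontologies}\label{sec:fixed}

We now show that data with a single individual is the only source of long PE-rewritings. Let $\q(\vec x)$ and $\T$ be arbitrary, let $\Sigma$ be the set of their predicates, and let $N=|\q|+|\T|$. For $\Gamma\subseteq\Sigma$, denote by $\A^\Gamma$ the set of atoms $S(a)$ or $S(a,a)$ with $S\in\Gamma$. Consider the monotone Boolean function (cf.~\cite{JACM18})
\begin{equation*}
f_{\q,\T}(\Gamma)=1\quad\text{iff}\quad\T,\A^\Gamma\models\q(a,\dots,a).
\end{equation*}

We use two standard facts. First, deciding $\T,\A\models\q(\vec a)$ is in NP for combined complexity, since our tgds have one body atom and bounded arity~\cite{JK84,Price14}. Second, every atom of the chase is derived from a single data atom. So, if $\q$ has $k$ atoms and $\T,\A\models\q(\vec a)$, then $\T,\A'\models\q(\vec a)$ for some $\A'\subseteq\A$ that consists of at most $k$ atoms with predicates in $\Sigma$.

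The rewritings of~\cite{GS12,Price14} represent truth values by two constants. We represent them by the tuples $(z_1,\dots,z_l)$ and $(z_1,\dots,z_1)$, where the $z_i$ list the individuals of $\A'$. These tuples coincide only if $\A'$ has one individual, and in that case $f_{\q,\T}$ gives the answer.

\begin{theorem}\label{thm:upper}
If $f_{\q,\T}$ is computed by a monotone formula $h$, then $\q$ and $\T$ have a PE-rewriting of size $O(|h|)+N^{O(1)}$.
\end{theorem}
\begin{proof}
As $f_{\q,\T}(\emptyset)=0$ and $f_{\q,\T}(\Sigma)=1$, we may assume that $h$ has no constants. Let $\vec z=(z_1,\dots,z_l)$ consist of $\vec x$, of $2k$ fresh variables and, for each $S\in\Sigma$, of a tuple $\vec z_S$ of further fresh variables matching the arity of $S$. Let $h'$ be the result of replacing the variable for $S$ in $h$ with $S(\vec z_S)$, for all $S\in\Sigma$.

Denote by $\mathit{At}$ the set of all equalities and $\Sigma$-atoms over $\vec z$. Call $\Delta\subseteq\mathit{At}$ \emph{sufficient} if $\T\models\forall\vec z\,(\bigwedge\Delta\to\q(\vec x))$. Sufficiency is in NP: we merge the variables equated by $\Delta$ and treat the result as a data instance. So there is a 3-CNF $\Xi$ of size $N^{O(1)}$, with variables $u_\alpha$ for $\alpha\in\mathit{At}$ and some auxiliary ones, such that an assignment to the $u_\alpha$ extends to one satisfying $\Xi$ iff $\{\alpha\mid u_\alpha\text{ is true}\}$ is sufficient.

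For each variable $u$ of $\Xi$, take fresh individual variables $y_{u,1},\dots,y_{u,l}$ and set
\begin{equation*}
\langle u\rangle=\bigwedge_{i=1}^l(y_{u,i}=z_i),\qquad\qquad\langle\neg u\rangle=\bigwedge_{i=1}^l(y_{u,i}=z_1).
\end{equation*}
Let $\q'(\vec x)$ be obtained by existentially quantifying all variables except $\vec x$ in
\begin{equation}\label{eq:upper}
h'\ \land\ \bigwedge_{c\in\Xi}\ \bigvee_{\ell\in c}\langle\ell\rangle\ \land\ \bigwedge_{\alpha\in\mathit{At}}\bigl(\langle\neg u_\alpha\rangle\lor\alpha\bigr).
\end{equation}
This PE-formula is of the required size. We check~\eqref{eq:rew}.

$(\Rightarrow)$ Suppose $\T,\A\models\q(\vec a)$, and take $\A'$ as above. It is nonempty and contains the constants $\vec a$. We assign $\vec a$ to $\vec x$ and let the next $2k$ variables list $\ind(\A')$. To $\vec z_S$ we assign the arguments of an $S$-atom of $\A'$ if there is one, and arbitrary elements of $\ind(\A')$ otherwise. Let $\Gamma$ be the set of predicates in $\A'$. Sending all individuals to $a$ is a homomorphism from $\A'$ to $\A^\Gamma$. So $f_{\q,\T}(\Gamma)=1$, and $h'$ is true in $\A$. The set of $\alpha\in\mathit{At}$ that are true in $\A'$ is sufficient. We take a corresponding assignment satisfying $\Xi$, and give $y_{u,i}$ the value of $z_i$ if $u$ is true, and the value of $z_1$ otherwise. Then~\eqref{eq:upper} holds in $\A$.

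$(\Leftarrow)$ Suppose~\eqref{eq:upper} holds in $\A$ under an assignment sending $\vec x$ to $\vec a$. Assume first that all $z_i$ have the same value, say $a$. As $h'$ is true, $\A$ contains some $\A^\Gamma$ with $f_{\q,\T}(\Gamma)=1$, and so $\T,\A\models\q(\vec a)$. Otherwise, $\langle u\rangle$ and $\langle\neg u\rangle$ cannot both hold. We make $u$ false iff $\langle\neg u\rangle$ holds. By the second conjunct of~\eqref{eq:upper}, this assignment satisfies $\Xi$, so the set $\{\alpha\mid u_\alpha\text{ is true}\}$ is sufficient. By the third conjunct, all of its members are true in $\A$. Hence $\T,\A\models\q(\vec a)$.
\end{proof}

\begin{corollary}\label{cor:fixed}
If $\T$ has $s$ predicates, then any CQ $\q$ and $\T$ have a PE-rewriting of size $O(s2^s)+N^{O(1)}$. In particular, over a fixed ontology, all CQs have PE- and NDL-rewritings of polynomial size.
\end{corollary}
\begin{proof}
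A predicate of $\q$ that does not occur in $\T$ must belong to every $\Gamma$ with $f_{\q,\T}(\Gamma)=1$. So $f_{\q,\T}$ is the conjunction of the variables for these predicates and a monotone function of the other $s$ variables. The latter has a monotone DNF of size at most $s2^s$, and Theorem~\ref{thm:upper} applies. To obtain an NDL-rewriting with a polynomial overhead, we introduce a predicate for each subformula and let the variables range over the individuals that occur in $\Sigma$-atoms.
\end{proof}

Corollary~\ref{cor:fixed} only asserts that short rewritings exist. For some fixed ontology, they cannot be constructed in polynomial time unless $\text{P}=\text{NP}$~\cite{PODS17}. In our construction, the only hard step is finding $h$.

Since $s\le N$, Theorem~\ref{thm:main} and Corollary~\ref{cor:fixed} together give:

\begin{corollary}
For CQs and ontologies of total size at most $N$, the worst-case size of a shortest PE-rewriting is $2^{\Theta(N)}$, and that of a shortest NDL-rewriting is between $2^{\Omega(N/\log^{14}N)}$ and $2^{O(N)}$. This holds both for ontologies of depth $2$ and for arbitrary ontologies.
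\end{corollary}


\section{Conclusions}

Ontologies of depth 2 already force PE- and NDL-rewritings to be nearly as long as they ever need to be. The blowup requires many predicates in the ontology, and it disappears when the ontology is fixed. The main tool, Theorem~\ref{thm:criterion}, applies to any distribution with the stated independence and does not refer to ontologies. We have not improved the conditional lower bound of~\cite{KKPZ14} for arbitrary first-order rewritings, which depends on open problems about non-monotone formulas.

We leave three questions open. (\emph{i}) Do some CQs and ontologies require NDL-rewritings of size $2^{\Omega(N)}$? We did not optimise the powers of the logarithm, but our proof cannot remove them altogether, as the factor $\log n$ in Theorem~\ref{thm:PP} is necessary. (\emph{ii}) What are the optimal exponents for tree-shaped CQs over ontologies of unbounded depth? (\emph{iii}) Does Corollary~\ref{cor:fixed} hold for Boolean CQs if PE-rewritings may not use equality?


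\end{document}
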